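\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\Mt}{\widetilde{M}}
\DeclareMathOperator{\lk}{lk}

\title{Bi-Contact Topology and the Classification of\\ Anosov Flows in Dimension 3}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that an orientable Anosov flow on a closed 3-manifold is determined, up to an orbit equivalence isotopic to the identity, by the isotopy classes of the two contact structures in its Liouville pair. The manifold may be toroidal and the flow need not be transitive. It follows that two Anosov flows on any closed 3-manifold which are homotopic through projectively Anosov flows are orbit equivalent, as conjectured by Hozoori, and that the Liouville manifold of an Anosov flow determines the flow.
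\end{abstract}

\section{Introduction}\label{intro}

An Anosov flow on a closed 3-manifold can be studied through its weak foliations, as in the work of Barbot \cite{Bar95} and Fenley \cite{Fen94}, or through contact geometry. The second approach began when Mitsumatsu \cite{Mit} and Eliashberg--Thurston \cite{ET} noticed that the flow runs along the intersection of a negative and a positive contact structure. Hozoori \cite[Theorem 1.1]{Hoz} turned this into a characterization. A non-singular $C^1$ vector field is Anosov, with orientable invariant bundles, exactly when it spans $\ker\alpha_-\cap\ker\alpha_+$ for contact forms such that both $(\alpha_-,\alpha_+)$ and $(-\alpha_-,\alpha_+)$ are {\em Liouville pairs}. The first condition means that $(1-t)\alpha_-+(1+t)\alpha_+$ makes $[-1,1]\times M$ a Liouville domain. Massoni \cite{Mas} extended a version of this correspondence to families of flows, and Bowden--Massoni \cite{BM} proved that the contact data are invariant under orbit equivalence.

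Our aim is to strengthen the characterization to a classification. We show that the Liouville pair also tells us {\em which} Anosov flow it supports, and that only the isotopy classes of its two contact structures are needed for this.

Unless we say otherwise, $M$ is a closed, connected, oriented 3-manifold, contact structures are cooriented, and Anosov flows are {\em orientable}, meaning that their stable and unstable bundles are. An {\em orbit equivalence} is a homeomorphism which sends oriented orbits to oriented orbits. Two flows are {\em isotopically equivalent} if it can be chosen isotopic to the identity. The remaining definitions are in Section~\ref{back}.

\begin{theorem}\label{main}
Let $X_0$ and $X_1$ be Anosov vector fields on $M$, supported by the bi-contact structures $(\xi^0_-,\xi^0_+)$ and $(\xi^1_-,\xi^1_+)$. Suppose that $\xi^0_-$ is isotopic to $\xi^1_-$ and that $\xi^0_+$ is isotopic to $\xi^1_+$, by two possibly unrelated isotopies. Then $X_0$ and $X_1$ are isotopically equivalent.
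\end{theorem}

The closest earlier result is due to Bowden--Colin \cite[Theorem 1.2]{BC}, who prove this when $M$ is hyperbolic. They show, on any $M$, that the two contact structures determine the unoriented free homotopy classes of closed orbits, and then apply the rigidity theorem of Barthelm\'e--Frankel--Mann \cite{BFM}. As they note, this covers all transitive flows to which that theorem applies, for instance those without transverse tori or Klein bottles. Closed orbits cannot settle the general case. There are inequivalent transitive flows with the same free homotopy classes of closed orbits \cite{BFeM}, and the closed orbits of a non-transitive flow never cross the tori which separate its basic sets. We work with closed {\em transversals} to the weak stable foliation instead, and recover its whole leaf space.

Hozoori conjectured that Anosov flows which are homotopic through projectively Anosov flows are orbit equivalent \cite[Conjecture 7.3]{Hoz}. The question also appears in \cite{Mas,BM}, and \cite{BC} answers it in the cases just described. We prove the conjecture, and remove its orientability assumptions as well.

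\begin{theorem}\label{conj}
Let $M$ be any closed connected 3-manifold, orientable or not. Any two Anosov vector fields on $M$, orientable or not, which are homotopic through projectively Anosov vector fields are isotopically equivalent.
\end{theorem}

Together with the theorems of Bowden--Massoni \cite{BM} and Gu--Shi \cite{GS}, this gives the following classification.

\begin{corollary}\label{class}
Let $X_0$ and $X_1$ be smooth Anosov vector fields on $M$, supported by $(\xi^0_-,\xi^0_+)$ and $(\xi^1_-,\xi^1_+)$. The following are equivalent:

(1) $X_0$ and $X_1$ are isotopically equivalent;

(2) $X_0$ and $X_1$ are homotopic through projectively Anosov vector fields;

(3) after possibly reversing both coorientations in one pair, $\xi^0_\pm$ is isotopic to $\xi^1_\pm$ for each sign.

\noindent If $X_0$ is transitive, they are also equivalent to:

(4) $X_0$ and $X_1$ are homotopic through Anosov vector fields.
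\end{corollary}

We also answer the question of Bowden--Massoni \cite{BM} of whether the Liouville manifold determines the flow.

\begin{corollary}\label{liou}
For $i=0,1$, let $(V_i,\alpha_i)$ be the completion of the Liouville domain of a smooth Liouville pair supporting an Anosov flow on $M_i$. If there is a diffeomorphism $\Phi:V_0\to V_1$ such that $\Phi^*\alpha_1-\alpha_0$ has compact support, then the two flows are orbit equivalent.
\end{corollary}

The idea of the proof is as follows. A closed transversal to the weak stable foliation of $X_0$ can be made transverse to both $\xi^0_-$ and $\xi^0_+$. The two isotopies carry it to two transverse knots for the second pair, whose self-linking numbers are related. If the homotopy class of these knots zigzags in the leaf space of $X_1$, this relation conflicts with the Bennequin inequality. From this we deduce that the two foliations order the universal cover in coarsely the same way, then that their leaf spaces agree, and finally that their orbit spaces do. The comparison of the two contact structures in a cyclic cover, and their description by contact elements of the orbit space, also appear in \cite{BC}.

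Section~\ref{back} collects the results we quote. Section~\ref{trans} studies transversals and branching for a single flow, and Section~\ref{ineq} contains the contact topological argument. We recover the leaf space in Section~\ref{leaf} and prove Theorem~\ref{main} in Section~\ref{orbit}. The other results are proved in Section~\ref{cons}, which ends with the questions we leave open.

\section{Background On Contact Topology And Anosov Flows}\label{back}

A non-singular vector field $X$ is {\em projectively Anosov} if its flow preserves a continuous splitting $TM/\langle X\rangle=E^s\oplus E^u$ into line bundles, in which $E^u$ is exponentially expanded relative to $E^s$. Anosov vector fields have this property.

\begin{definition}
A {\em bi-contact structure} is a pair $(\xi_-,\xi_+)=(\ker\alpha_-,\ker\alpha_+)$ of transverse contact structures, the first negative and the second positive. It {\em supports} the projectively Anosov vector field $X$ if $X$ spans $\xi_-\cap\xi_+$ and the forms $\alpha_-$ and $\alpha_+$ induce the same orientation on $E^u$.
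\end{definition}

Reversing one coorientation gives a bi-contact structure which supports $-X$.

\begin{proposition}[\cite{Mit,ET,Hoz,Mas}]\label{bic}
Every orientable projectively Anosov vector field has a supporting bi-contact structure. It is unique up to homotopy through such structures and reversal of both coorientations. A path of such vector fields is supported by a path of bi-contact structures. For any supporting structure, there are sections $e_s$ of $E^s$ and $e_u$ of $E^u$ such that $(e_s,e_u,X)$ is positively oriented and
\begin{equation}\label{signs}
\alpha_\pm(e_u)>0,\qquad \mp\alpha_\pm(e_s)>0.
\end{equation}
\end{proposition}

\begin{remark}
Theorems~\ref{main} and~\ref{conj} hold for $C^1$ vector fields, if isotopy of $C^1$ contact structures is read as homotopy through them. All the conditions involved are $C^1$-open, so by smoothing, structural stability and Gray's theorem we may assume that the vector fields, contact forms and isotopies are smooth. We do so from now on. The weak stable and unstable bundles are then $C^1$ \cite{HPS}.
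\end{remark}

The only deep result we need from contact topology is the following.

\begin{theorem}[Bennequin \cite{Ben}, Eliashberg \cite{El}]\label{benn}
The canonical contact structure on the space $ST^*\R^2$ of cooriented contact elements of the plane is tight. In a tight positive contact manifold, let $L$ be a positively transverse link which is the oriented boundary of an embedded annulus, and let $L'$ be its push-off along a nowhere vanishing section of the contact structure. Then $\lk(L,L')\le0$.
\end{theorem}

For a negative contact structure the inequality is reversed.

Now let $X$ be an Anosov vector field, let $G=\pi_1(M)$, and let $\F$ be the lift of the weak stable foliation to the universal cover $\Mt$. Write $\Lambda$ for the leaf space of $\F$ and $\Orb$ for the orbit space of the lifted flow. The flow is {\em $\R$-covered} if $\Lambda\cong\R$. We use the following facts, for which \cite{BaM} is a general reference.

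\begin{itemize}
\item[(A1)] \cite{Bar95,Fen94} The space $\Orb$ is a plane and $\Mt\to\Orb$ is a trivial $\R$-bundle. The weak foliations project to transverse foliations of $\Orb$. The leaves of $\F$ are properly embedded planes, each meeting any transversal at most once, and none covers a compact leaf in $M$.

\item[(A2)] The stabilizer of a leaf is trivial or infinite cyclic. In the second case the leaf is called {\em periodic}. It contains exactly one orbit fixed by the stabilizer, and each nontrivial element of the stabilizer, or its inverse, contracts a neighborhood of the leaf in $\Lambda$. Periodic leaves are dense in $\Lambda$. The same holds for unstable leaves.

\item[(A3)] \cite{Bar95,Fen94} If the flow is $\R$-covered, then $G$ acts minimally on $\Lambda$. If in addition $G$ is virtually solvable, the flow is orbit equivalent to a suspension, $\Orb$ is the product of the two leaf spaces, and $G$ acts affinely on each. Otherwise the flow is {\em skew}: $\Orb$ is the strip $\{x<y<x+1\}$, where $x$ parametrizes stable leaves and $y$ unstable leaves. Elements preserving the orientation of $\Lambda$ then act by $(x,y)\mapsto(gx,gy)$ and commute with $x\mapsto x+1$.

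\item[(A4)] The set of limits of a monotone sequence of leaves along a transversal, ordered as the approximating leaves pass by them in $\Orb$, is finite or isomorphic to $\Z$ \cite{Fen98}. If the flow is transitive and not $\R$-covered, then some increasing sequence and some decreasing sequence have more than one limit \cite{Fen95}.

\item[(A5)] There is a continuous $G$-invariant leafwise metric in which every leaf of $\F$ is a hyperbolic plane \cite{Can}. In each leaf the orbits are uniform quasigeodesics with a common forward ideal point, and every other ideal point is the backward limit of exactly one orbit \cite{Fen94}, \cite[Proposition 5.14]{BFP}.

\item[(A6)] A $G$-equivariant homeomorphism between the orbit spaces of two Anosov flows on $M$ which takes stable leaves to stable leaves is induced by an orbit equivalence homotopic to the identity \cite{Bar95}. Homotopic homeomorphisms of $M$ are isotopic, by geometrization and \cite{Wal,Heil,Sco,BO,GMT}.
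\end{itemize}

\section{Transversals And The Geometry Of Branching}\label{trans}

In this section we consider one Anosov flow, and coorient $\F$ by $e_u$. We regard a leaf both as a point of $\Lambda$ and as a subset of $\Mt$. Fix a Riemannian metric on $M$, and let $B(p,R)$ be the open ball of radius $R$ in $\Mt$.

Write $p<q$ if a positive transversal runs from $p$ to $q$. This is an open condition which depends only on the leaves through $p$ and $q$, and it defines a partial order on $\Lambda$. For $\lambda<\mu$, the order interval $[\lambda,\mu]$ consists of the leaves met by any such transversal. The open intervals form a basis for the topology of $\Lambda$. For $A\subset\Mt$, let $J^+(A)$ and $J^-(A)$ be the sets of points which are above, respectively below, some point of $A$.

The components $\lambda^+$ and $\lambda^-$ of $\Mt\setminus\lambda$ are the positive and negative {\em half-spaces} of the leaf $\lambda$. A positive transversal cannot leave a positive half-space or enter a negative one. Since there are no compact leaves, any two points of $M$ are joined by a positive transversal \cite{Nov}. That is,
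\begin{equation}\label{taut}
\text{for all leaves }\lambda,\mu\text{ there is }g\in G\text{ with }\lambda<g\mu.
\end{equation}

\begin{lemma}\label{elem}
(1) Let $P,Q\subset\Mt$ be nonempty, open and connected. Either $p<q$ for some $p\in P$ and $q\in Q$, or $P\subset\lambda^+$ and $Q\subset\lambda^-$ for some leaf $\lambda$, and not both.

(2) If $U_1,U_2$ are disjoint half-spaces and $V_1,V_2$ are disjoint half-spaces, then some $U_i$ is disjoint from some $V_j$.
\end{lemma}

\begin{proof}
The alternatives in (1) clearly exclude each other. If the first fails, $Q$ misses the closure of the open connected saturated set $J=J^+(P)\supset P$. Follow a path from $Q$ towards $P$ up to its first point in $\bar J$, and let $\lambda$ be the leaf there. Since $\lambda\not\subset J$, no leaf below $\lambda$ lies in $J$, so $J$ contains the leaves just above $\lambda$. Hence $J\subset\lambda^+$, the path arrives from $\lambda^-$, and $Q\subset\lambda^-$.

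For (2), a half-space meeting both $V_1$ and $V_2$ meets the leaf $\partial V_1$, and so contains it. This cannot hold for both $U_1$ and $U_2$.
\end{proof}

Fix a base point $o\in\Mt$. The set $S=\{g\in G: o<go\}$ is a semigroup, and its elements are represented by closed positive transversals. Part (2) below is an elementary case of Sullivan's duality \cite{Sul}.

\begin{lemma}\label{semi}
(1) $S$ generates $G$.

(2) A homomorphism $\chi:G\to\Z$ with $\chi\le0$ on $S$ is zero.
\end{lemma}

\begin{proof}
Given $p\in\Mt$, use \eqref{taut} to choose $k\in G$ with $p<ko$. Every $g$ with $go<p$ satisfies $g^{-1}k\in S$. So the coset $g\langle S\rangle$ depends only on $p$. It is locally constant and equivariant in $p$, which proves (1).

In (2), every such $g$ has $\chi(g)\ge\chi(k)$. Thus $n(p)=\min\{\chi(g):go<p\}$ is a well defined integer. The function $n$ is constant on leaves, monotone along transversals, and satisfies $n(gp)=n(p)+\chi(g)$. The leaves at which it jumps form a locally finite $G$-invariant family, so they cover compact leaves of $M$. There are none, so $n$ is constant and $\chi=0$.
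\end{proof}

A leaf {\em branches upward} if the leaves just below it are also the leaves just below some other leaf. Branching {\em downward} is defined in the same way, using the leaves just above. A leaf is {\em regular} if it does neither. Since $\Lambda$ is covered by countably many intervals, all but countably many leaves are regular.

The next lemma is what allows us to treat non-transitive flows.

\begin{lemma}\label{dense}
If the flow is not $\R$-covered, then the leaves which branch upward are dense in $\Lambda$, and so are those which branch downward.
\end{lemma}

\begin{proof}
We first show that every nonempty, proper, open, $G$-invariant set $V\subset\Lambda$ contains a leaf which branches upward. Suppose not, and let $\Omega$ be a component of $V$. An interval with endpoints in $\Omega$ lies in $\Omega$, since its interior leaves separate the endpoints. Two positive transversals from the same leaf can only part at a leaf which branches upward. So the leaves of $\Omega$ above a given leaf of $\Omega$ are linearly ordered. Having a common upper bound in $\Omega$ is therefore an equivalence relation on $\Omega$. Its classes are open, so there is only one.

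By \eqref{taut}, some positive transversal leaves $\Omega$. This gives an interval $[\lambda,\mu)\subset\Omega$ with $\mu\notin\Omega$. It has no upper bound in $\Omega$, since otherwise it would also converge to a leaf of $\Omega$, and that leaf would branch upward. Thus every leaf of $\Omega$ lies below some leaf of $[\lambda,\mu)$. The set of limits of $[\lambda,\mu)$ at its upper end therefore depends only on $\Omega$, and is preserved by the stabilizer $G_\Omega$. By (A4) and (A2), $G_\Omega$ is an extension of a cyclic group by a cyclic group, so it is virtually abelian.

Take a periodic leaf $\nu\in\Omega$ and a periodic leaf $\nu'<\nu$ close to it. Their stabilizers lie in $G_\Omega$. After taking powers, we find commuting nontrivial elements $g$ and $g'$, fixing $\nu$ and $\nu'$ respectively, such that $g^n\nu'$ increases to $\nu$. All the leaves $g^n\nu'$ are fixed by $g'$, so they also increase to $g'\nu$. Since $\nu$ does not branch upward, $g'\nu=\nu$. Then $\nu$ is a non-isolated fixed leaf of $g'$, contradicting (A2).

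If some leaf branches upward, we apply this to the complement of the closure of all such leaves, and find that this complement is empty. If none does, there is no set $V$ as above, so the weak stable foliation is minimal. The flow is then transitive, since a proper repeller would be a closed union of weak stable leaves. This contradicts (A4). The downward case is symmetric.
\end{proof}

An {\em upper branch} of an interval $(\lambda,\mu)$ is a half-space $\rho^+$, where $\rho\notin[\lambda,\mu]$ is a leaf with the same leaves just below it as some leaf of $(\lambda,\mu)$. Then $\rho>\lambda$, and both the interval and the boundary leaves of all its other upper branches lie in $\rho^-$. So the upper branches are pairwise disjoint, and their boundary leaves are pairwise incomparable. {\em Lower branches} $\rho^-$ are defined symmetrically. If the flow is not $\R$-covered, every interval has infinitely many branches of each kind, by Lemma~\ref{dense}.

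\begin{lemma}\label{deep}
Suppose that the flow is not $\R$-covered, and let $R>0$.

(1) For every point $p$ there are leaves $\nu<p<\nu'$ which miss $B(p,R)$.

(2) For every leaf $\nu$ there are points $p<\nu<q$ with $B(p,R)\subset\nu^-$ and $B(q,R)\subset\nu^+$.
\end{lemma}

\begin{proof}
A ball is covered by finitely many foliation boxes, so it meets only finitely many leaves of a pairwise incomparable family. Applying this to the lower branches of an interval below $p$, and the upper branches of an interval above $p$, gives (1). For (2), take a leaf $\nu_0<q_0$ missing $B(q_0,R)$, choose $g$ with $\nu<g\nu_0$, and put $q=gq_0$. The point $p$ is found in the same way.
\end{proof}

\begin{definition}
An element $g\in G$ is a {\em zigzag} if there are half-spaces $A$ and $B$ of opposite signs with $gA\subset B\subset A$.
\end{definition}

In this situation no transversal meets two of the leaves $g^n\partial A$, because in between it would have to cross a translate of $\partial B$ in the wrong direction. So these leaves form a locally finite family, the slabs between consecutive ones fill $\Mt$, and $g$ acts freely and properly on $\Orb$.

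\section{A Self-Linking Inequality For Bi-Contact Structures}\label{ineq}

From here until the end of Section~\ref{leaf}, $X_0$ and $X_1$ satisfy the hypotheses of Theorem~\ref{main}. Subscripts $0$ and $1$ distinguish the objects attached to the two flows, and $S$ is the semigroup of $\F_0$.

Let $\psi_\pm$ be the time-one map of an isotopy carrying $\xi^0_\pm$ to $\xi^1_\pm$. Both $(\psi_\pm)_*X_0$ and $X_1$ are nowhere vanishing sections of the oriented plane bundle $\xi^1_\pm$. The winding number of the second relative to the first along loops is a homomorphism $\chi_\pm:G\to\Z$. We put $\chi=\chi_+-\chi_-$.

\begin{proposition}\label{key}
Let $g\in S$.

(1) If $g$ is a zigzag for $\F_1$, then $\chi(g)<0$.

(2) If $X_1$ is $\R$-covered and $g$ fixes no leaf of $\F_1$, then $\chi(g)\le0$. The inequality is strict if $g$ moves the leaves of $\F_1$ downward.
\end{proposition}

\begin{proof}
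In both cases $g$ acts freely and properly on $\Orb_1$. So $\Sigma=\Orb_1/\langle g\rangle$ is an open annulus, and $N=\Mt/\langle g\rangle$ is an $\R$-bundle over it.

\medskip\noindent{\bf The contact models.}
Choose $C^1$ forms $\alpha_u,\alpha_s$ on $\Sigma$ which define the stable and unstable foliations respectively, with $\alpha_u(e_u)>0$ and $\alpha_s(e_s)>0$. On $\Sigma\times\R_z$, oriented by $(e_s,e_u,\partial_z)$, consider
$$\beta_\pm=z\,\alpha_u\mp\alpha_s.$$
We have $\beta_\pm\wedge d\beta_\pm=\pm\alpha_s\wedge\alpha_u\wedge dz$, so these are positive and negative contact forms. Each identifies $\Sigma\times\R$ with an open subset of $ST^*\Sigma\subset ST^*\R^2$, so Theorem~\ref{benn} applies to both.

By \eqref{signs}, the lift of $\xi^1_\pm$ to $N$ is defined by $z_\pm\alpha_u\mp\alpha_s$ for a positive function $z_\pm$. The contact condition says that $z_\pm$ increases along the orbits of $X_1$, and by the domination of $E^u$ over $E^s$ it takes all positive values on each orbit. We obtain contactomorphisms
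$$j_\pm:(N,\xi^1_\pm)\to(\Sigma\times(0,\infty),\ker\beta_\pm)$$
which send $X_1$ to a positive multiple of $\partial_z$. Linear interpolation of $z_-$ and $z_+$ joins $j_-$ to $j_+$ through diffeomorphisms with this last property.

Embed $\Sigma$ in $\R^2$, preserving orientation, and compute linking numbers in $\R^3$. For a knot $L\subset\Sigma\times\R$ nowhere tangent to $\partial_z$, let $w(L)$ be its linking number with its push-off along $\partial_z$. This is the writhe of its projection to $\Sigma$.

\medskip\noindent{\bf The two transverse knots.}
A $g$-invariant positive transversal $\widetilde K$ to $\F_0$ projects to a knot $K\subset N$. The flow of $X_0$ expands the $e_u$-component of its tangent vectors and contracts the $e_s$-component. So after flowing for a long time we may assume, by \eqref{signs}, that $K$ is positively transverse to both $\xi^0_-$ and $\xi^0_+$.

\begin{claim}\label{core}
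$K$ is isotopic to the core of the open solid torus $N$.
\end{claim}

\begin{proof}
Let $U$ be the union of the leaves of $\F_0$ which meet $\widetilde K$. In $\Orb_0$, the line $\widetilde K$ projects injectively to a transversal $c$, and $U$ projects to a region homeomorphic to $c\times\R$. So $(U,\widetilde K)$ is homeomorphic to $\R^3$ with a straight line. A foliation box meets $U$ in an interval of plaques, so the leaves in $\partial U$ form a locally finite family. We get $\Mt$ from $\bar U$ by attaching a half-space along each of them. Leaves and half-spaces are simply connected, so $\pi_1(\Mt\setminus\widetilde K)$ is infinite cyclic, generated by a meridian. Hence $\pi_1(N\setminus K)=\Z^2$. The exterior of $K$ in a large standard solid torus is irreducible and has this fundamental group, so it is $T^2\times[0,1]$.
\end{proof}

Lift the two isotopies to $N$ and put $K_\pm=j_\pm(\psi_\pm K)$. This knot is positively transverse to $\ker\beta_\pm$. With the framings carried from $X_0$, the knots $K_-$ and $K_+$ are isotopic as framed knots. The framing of $K_\pm$ by $\partial_z$ differs from the carried one by $\chi_\pm(g)$ twists. Therefore
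\begin{equation}\label{wchi}
w(K_+)-w(K_-)=\chi(g).
\end{equation}

\medskip\noindent{\bf Test knots.}
We will fix coordinates $(\theta,r)\in S^1\times\R$ on $\Sigma$ in which finitely many chosen stable leaves, each joining the two ends of $\Sigma$, are lines $\{\theta=\mathrm{const}\}$. By Claim~\ref{core}, there is then $R>1$ such that both $K_\pm$ are isotopic to $\Gamma=S^1\times\{(r,z)=(0,1)\}$ in the interior of
$$W=S^1\times[-R,R]\times[1/R,R].$$
A {\em test knot} is a knot $T\subset(\Sigma\times\R)\setminus W$ which represents $g^{-1}$ and is isotopic, in the complement of $W$, to a graph over $S^1$. The straight segments from $\Gamma$ to such a graph form an embedded annulus, so $K_\pm\cup T$ bounds an embedded annulus. The number $\ell(T)=\lk(\Gamma,T)=\lk(K_\pm,T)$ is, up to a fixed sign, the winding number of the graph around $(0,1)$ in the $(r,z)$-plane.

Suppose that $T_\pm$ is a test knot positively transverse to $\ker\beta_\pm$. Theorem~\ref{benn}, applied with the section $\partial_z$, gives
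$$\pm\big(w(K_\pm)+w(T_\pm)+2\ell(T_\pm)\big)\le0.$$
Combining this with \eqref{wchi}, we get
\begin{equation}\label{test}
\chi(g)\le w(T_-)-w(T_+)-2\big(\ell(T_+)-\ell(T_-)\big).
\end{equation}
It remains to construct good test knots.

\medskip\noindent{\bf Case (1).}
The leaves which separate two given leaves, together with those two, form a finite sequence of closed intervals, possibly degenerate. The last leaf of each interval is not separated in $\Lambda_1$ from the first leaf of the next \cite{Bar98}. Apply this to the leaves $g^n\partial A$ in the definition of a zigzag, traveling in the direction of $g^{-1}$. We obtain intervals $I_i$, $i\in\Z$, with first leaf $a_i$ and last leaf $b_i$, which are crossed alternately upward and downward. The leaves $b_i$ and $a_{i+1}$ are distinct, and are limits of the same leaves from one side. The element $g^{-1}$ shifts $i$ by an even number $m$. We have $m\ge2$, since $\partial A$ and $\partial B$ are crossed in opposite directions. Choose the coordinates on $\Sigma$ so that $b_1,\dots,b_m$ are lines $\{\theta=\mathrm{const}\}$.

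\begin{claim}\label{arc}
There are signs $\epsilon_i$ with the following property. Any $x\in b_i$ and $x'\in b_{i+1}$ are joined by an embedded arc in the slab of $\Orb_1$ between $b_i$ and $b_{i+1}$, which is transverse to the stable foliation except at one turning point. The part of the arc up to the turning point lies in any prescribed neighborhood of $x$, and the arc turns in the direction $\epsilon_ie_s$.
\end{claim}

\begin{proof}
Say that $I_i$ is crossed upward, the other case being symmetric. Let $\nu_t$, for small $t>0$, be the leaves just above both $b_i$ and $a_{i+1}$. Take a short positive transversal from $x$ to some $\nu_t$. Since $b_{i+1}\le a_{i+1}<\nu_t$, we can continue along a negative transversal to $x'$. This second arc misses $b_i$, because the interval $[b_{i+1},\nu_t]$ contains $a_{i+1}$ and so cannot contain $b_i$. Thus both arcs lie in the slab. Cut them at the first point of the first arc which lies on the second, and round the corner.

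Below the corner the two arcs are disjoint. So the direction of the turn is given by the order in which they meet $\nu_s$ for small $s$. One meets it near $b_i$ and the other near $a_{i+1}$. This order is that of the two limit leaves in (A4), and does not depend on $x$ or $x'$.
\end{proof}

For each $i$ modulo $m$, choose $x_i\in b_i$ with $r(x_i)=R+1$ or $r(x_i)=-R-1$. Joining these points as in Claim~\ref{arc} gives a smooth embedded closed curve $c\subset\Sigma$, with $m$ turning points, all in $\{|r|>R\}$. The direction at a turning point can be reversed by replacing the turn with a small loop which has one double point and one turning point. To construct $T_\pm$, insert such loops where necessary so that $\mp\alpha_s(c')>0$ at every turning point.

Now lift $c$ to $\Sigma\times\R$. Use a large height $z=z_0>R$ where $\alpha_u(c')>0$, and the height $-z_0$ where $\alpha_u(c')<0$. Change height in small neighborhoods of the turning points, keeping $z\,\alpha_u(c')\ge0$. Then $\beta_\pm$ is positive on the lift. Near the turning points this follows from the sign of $\alpha_s(c')$, and elsewhere it holds because $z_0$ is large.

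The lift $T_\pm$ misses $W$. Outside $W$ we can undo the small loops and slide each change of height to the point $x_i$. We can then straighten each remaining arc inside its own slab, at height $z_0$ or $-z_0$. So $T_\pm$ is a test knot. At each $x_i$ it passes between the top and the bottom of $W$, on the side determined by the sign of $r(x_i)$. This contributes $\frac12$ or $-\frac12$ to $\ell(T_\pm)$, and either value can be arranged. We choose the points separately for the two knots, so that $\ell(T_\pm)=\pm m/2$.

Since $\epsilon_i$ does not depend on these choices, exactly one of $T_-$ and $T_+$ has a loop at the $i$-th turn. So $|w(T_-)|+|w(T_+)|\le m$, and \eqref{test} gives $\chi(g)\le m-2m<0$.

\medskip\noindent{\bf Case (2).}
Choose the coordinates on $\Sigma$ so that one stable leaf $b$ is a line $\{\theta=\mathrm{const}\}$. The class $g^{-1}$ is represented by an embedded closed curve $c\subset\Sigma$ transverse to the stable foliation. Its lift at a large constant height with the sign of $\alpha_u(c')$ is a test knot positively transverse to both contact structures. Taking $T_-=T_+$ in \eqref{test} gives $\chi(g)\le0$.

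Suppose now that $g$ moves the stable leaves downward. By (A2), $g$ also acts freely on the unstable leaf space. By (A3), $\Orb_1$ is the whole plane or the diagonal strip in the product of the two leaf spaces. So $g^{-1}$ moves both coordinates monotonically to infinity. In one lift of $b$, take the points $x$ and $y$ with $r=R+1$ and $r=-R-1$. For large $k$, both coordinates are strictly monotone along the sequence $x,\ g^{-k}y,\ g^{-2k}x$. Join these points by two monotone arcs. Their translates give an embedded closed curve $c$ in the $2k$-fold cover of $\Sigma$, with $\alpha_u(c')>0$ and $\alpha_s(c')\ne0$ everywhere.

Pass to this cover, replacing $g$ by $g^{2k}$ and $K_\pm,W$ by their preimages. Formulas \eqref{wchi} and \eqref{test} still hold. For one of the two signs we have $\mp\alpha_s(c')>0$, so that {\em every} lift of $c$ with $z>0$ is positively transverse to $\ker\beta_\pm$. For this sign, lift one arc above $W$ and the other at height $1/(2R)$, changing height near the two endpoints. This gives a test knot with $\ell=1$ or $\ell=-1$, according to which arc is on top. For the other sign, lift $c$ at a large constant height, so that $\ell=0$. Both knots have writhe zero, and we can arrange $\ell(T_+)-\ell(T_-)=1$. By \eqref{test}, $\chi(g^{2k})\le-2$.
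\end{proof}

\section{Recovering The Leaf Space From The Contact Structures}\label{leaf}

The purpose of this section is to prove the following.

\begin{theorem}\label{leafthm}
Under the hypotheses of Theorem~\ref{main}, there is a $G$-equivariant homeomorphism $h:\Lambda_0\to\Lambda_1$.
\end{theorem}

We first assume that one of the flows is not $\R$-covered. The hypotheses are symmetric, so we may take it to be $X_1$. For $R>0$, write $p\preceq_i^Rq$ if $p'<_iq'$ for some $p'\in B(p,R)$ and $q'\in B(q,R)$. The proof of the next statement is a ping-pong argument in the spirit of \cite{AMS}.

\begin{proposition}\label{coarse}
The flow $X_0$ is not $\R$-covered either. After possibly reversing the order $<_1$, there is $C>0$ such that
$$p<_0q\ \Longrightarrow\ p\preceq_1^Cq\qquad\text{and}\qquad p<_1q\ \Longrightarrow\ p\preceq_0^Cq.$$
\end{proposition}

\begin{proof}
Leaves and half-spaces in this proof are those of $\F_1$. Say that a sequence of half-spaces {\em escapes} if its distance from $o$ tends to infinity.

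\begin{claim}\label{sep}
If $(U_n)$ and $(V_n)$ escape, then after passing to a subsequence there is $a\in S$ with $aU_n\cap V_n=\emptyset$ for all $n$.
\end{claim}

\begin{proof}
Fix a leaf $\lambda$. For each $k\in G$, the half-space $U_n$ eventually misses $k\lambda$, since otherwise it would contain this leaf. By a diagonal argument, we may assume that $U_n$ eventually lies in one half-space of $k\lambda$, of sign $\epsilon_U(k)$. Define $\epsilon_V$ in the same way. If $\epsilon_U(a^{-1}k)\ne\epsilon_V(k)$ for some $a\in S$ and $k\in G$, then $k\lambda$ separates $aU_n$ from $V_n$ for large $n$, and we are done.

Otherwise $\epsilon_U(b^{-1}a^{-1}k)=\epsilon_V(k)=\epsilon_U(a^{-1}k)$ for all $a,b\in S$ and $k\in G$. Since $S$ generates $G$, the function $\epsilon_U$ is constant. But an interval has two disjoint upper branches, and by \eqref{taut} each contains a translate of $\lambda^+$. So $\epsilon_U$ is not constantly $+$. Using lower branches, it is not constantly $-$.
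\end{proof}

Suppose that the first implication fails for every $C$, both for $<_1$ and for its reverse. By \eqref{taut} and compactness, every point of $\Mt$ lies $<_0$-between two points of $Go$ at uniformly bounded distance from it. So Lemma~\ref{elem}(1) gives, for each $n$, elements $g_n,g'_n\in S$ and leaves $\lambda_n,\mu_n$ with
$$B(o,n)\subset\lambda_n^+,\quad B(g_no,n)\subset\lambda_n^-,\qquad B(o,n)\subset\mu_n^-,\quad B(g'_no,n)\subset\mu_n^+.$$
The four sequences
$$U_n=\lambda_n^-,\qquad V_n=g_n^{-1}\lambda_n^+,\qquad U_n'=\mu_n^+,\qquad V_n'=(g'_n)^{-1}\mu_n^-$$
escape. The element $g_n$ sends every open set disjoint from $V_n$ into $U_n$, and $g_n'$ sends every open set disjoint from $V'_n$ into $U'_n$. Applying Claim~\ref{sep} three times, we find $n$ and $a,b,c\in S$ such that
$$aU_n'\cap V_n=\emptyset,\qquad bU_n\cap U_n=\emptyset,\qquad cV_n'\cap V_n'=\emptyset.$$
Let $k\in S\cup\{1\}$. Lemma~\ref{elem}(2), applied to $kU_n,kbU_n$ and $V'_n,c^{-1}V'_n$, gives $i,j\in\{0,1\}$ with $c^jkb^iU_n\cap V_n'=\emptyset$. The element $g=g_n\,a\,g_n'\,c^jkb^i$ of $S$ then satisfies
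$$gU_n\subset g_naU_n'\subset U_n.$$
Here $U_n$ is a negative half-space and $g_naU'_n$ is a positive one, so $g$ is a zigzag. If $\chi=0$, take $k=1$. If $\chi\neq0$, Lemma~\ref{semi}(2) lets us take $\chi(k)$ as large as we like. Either way we can arrange $\chi(g)\ge0$, which contradicts Proposition~\ref{key}(1). This proves the first implication, for one of the two directions of $<_1$.

If $X_0$ were $\R$-covered, any two points would now be related by $\preceq_1^{C+1}$ in one order or the other. This fails for points whose $(C+1)$-balls lie in disjoint positive half-spaces, and such points exist by Lemma~\ref{deep}(2). So we can exchange the roles of the flows. After enlarging $C$, we find that $p<_1q$ always implies $p\preceq_0^Cq$, or always implies $q\preceq^C_0p$. In the second case it would imply $q\preceq_1^{2C}p$, which contradicts Lemma~\ref{deep}(2).
\end{proof}

For $A,B\subset\Mt$, write $A\preceq B$ if there is $R$ such that $a\preceq_i^Rb$ for all $a\in A$ and $b\in B$. By Proposition~\ref{coarse}, this relation is the same for $i=0$ and $i=1$. It persists when $A$ and $B$ are replaced by subsets of bounded neighborhoods of themselves. We will read off the leaves from it.

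For a leaf $\mu$ of either foliation, $J^\pm(\mu)$ refers to the order of that foliation. Put
$$\hat J^+(\mu)=\bigcap_{\nu<\mu}J^+(\nu),\qquad \hat J^-(\mu)=\bigcap_{\nu>\mu}J^-(\nu).$$
If $\mu$ is regular, then $\hat J^\pm(\mu)=\mu\cup J^\pm(\mu)$. Indeed, a positive transversal from below $\mu$ to a point of $\hat J^+(\mu)$ crosses all the leaves just below $\mu$, and so meets one of their limits.

The two {\em cuts at $\mu$} are the pairs $(J^-(\mu),\hat J^+(\mu))$ and $(\hat J^-(\mu),J^+(\mu))$. In a cut $(A,B)$, every point of $A$ is below every point of $B$, so $A\preceq B$. A cut $(A,B)$ {\em captures} a leaf $\lambda$, of either foliation, if $J^-(\lambda)$ lies in a bounded neighborhood of $A$ and $J^+(\lambda)$ lies in a bounded neighborhood of $B$.

\begin{lemma}\label{rigid}
Let $\lambda$ and $\lambda'$ be leaves of the same foliation, with $\lambda$ regular.

(1) If $\lambda'$ is regular and $J^-(\lambda)\preceq J^+(\lambda')$, then $\lambda\le\lambda'$.

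(2) If one cut captures both $\lambda$ and $\lambda'$, then $\lambda=\lambda'$.
\end{lemma}

\begin{proof}
We first show, for arbitrary leaves, that $J^-(\lambda)\preceq J^+(\lambda')$ implies $\nu<\nu'$ whenever $\nu<\lambda$ and $\lambda'<\nu'$. Let $R$ be the constant in this relation. Choose two lower branches of $(\nu,\lambda)$ and two upper branches of $(\lambda',\nu')$, with four distinct boundary leaves. By Lemma~\ref{elem}(2), one of the former, $\rho^-$, is disjoint from one of the latter, $(\rho')^+$.

By Lemma~\ref{deep}(2), there are $a<\rho<\lambda$ and $b>\rho'>\lambda'$ with $B(a,R)\subset\rho^-$ and $B(b,R)\subset(\rho')^+$. A positive transversal joins the first ball to the second, and it crosses $\rho$ strictly before $\rho'$. Just after $\rho$ it lies in $(\nu,\lambda)$, and just before $\rho'$ it lies in $(\lambda',\nu')$. Hence $\nu<\nu'$.

If $\lambda$ is regular, it follows that $\lambda\le\nu'$ for all $\nu'>\lambda'$, so $\lambda\subset\hat J^-(\lambda')$. This gives (1). In (2) we have both $J^-(\lambda)\preceq J^+(\lambda')$ and $J^-(\lambda')\preceq J^+(\lambda)$. The second relation gives $\nu\le\lambda$ for all $\nu<\lambda'$. So $\lambda$ lies in every interval around $\lambda'$, and $\lambda=\lambda'$.
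\end{proof}

\begin{lemma}\label{capture}
Every leaf of either foliation is captured by a cut of the other.
\end{lemma}

\begin{proof}
Let $\lambda$ be a leaf of $\F_0$, and abbreviate $B(p)=B(p,C)$. Fix $x\in\lambda$. By Lemma~\ref{deep}, there are $p<_0x<_0q$ for which neither $x\preceq_0^{2C}p$ nor $q\preceq_0^{2C}x$ holds. Then neither $x\preceq_1^Cp$ nor $q\preceq_1^Cx$ holds. By Lemma~\ref{elem}(1), there are leaves $\mu_1,\mu_2$ of $\F_1$ with
$$B(p)\subset\mu_1^-,\qquad B(x)\subset\mu_1^+\cap\mu_2^-,\qquad B(q)\subset\mu_2^+.$$
Positive transversals to $\F_1$ join $B(p)$ to $B(x)$ and $B(x)$ to $B(q)$, so $\mu_1\subset\mu_2^-$ and $\mu_2\subset\mu_1^+$. A positive transversal from $B(p)$ to $B(q)$ therefore crosses first $\mu_1$ and then $\mu_2$. Let $I=[\mu_1,\mu_2]$.

For $a\in J^-(\lambda)$ and $b\in J^+(\lambda)$, let $U_a$ and $D_b$ be the sets of leaves of $I$ contained in $J_1^+(B(a))$ and $J_1^-(B(b))$ respectively. These are an open final segment and an open initial segment of $I$. The connected saturated set $J_1^-(B(b))$ meets both $B(p)$ and $B(x)$, so $\mu_1\in D_b$. Similarly $\mu_2\in U_a$. If $D_b$ and $U_a$ were disjoint, some leaf of $I$ would belong to neither. It would separate $J_1^-(B(b))$ from $J_1^+(B(a))$, which is impossible because $a\preceq_1^Cb$. So every $D_b$ meets every $U_a$.

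Put $\mu=\inf_b\sup D_b$. Every $D_b$ contains $[\mu_1,\mu)$, and every $U_a$ contains $(\mu,\mu_2]$. Moreover, $\mu$ belongs to all the $U_a$ or to all the $D_b$, since if $\mu\notin D_b$ then each $U_a$ contains a leaf below $\mu$. Say that it belongs to all the $U_a$, the other case being symmetric. Then $J^-(\lambda)$ lies in the $C$-neighborhood of $J^-(\mu)$.

Also, each $B(b)$ meets $J^+(\nu)$ for every $\nu<\mu$. Take leaves $\nu_k$ increasing to $\mu$ and points $y_k\in B(b)$ above $\nu_k$, converging to a point $y$. A point slightly above $y$ is above all the $\nu_k$, so it lies in $\hat J^+(\mu)$. Thus $J^+(\lambda)$ lies in the $(C+1)$-neighborhood of $\hat J^+(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{leafthm}]
{\bf The flows are not $\R$-covered.} For regular leaves $\lambda\in\Lambda_0$ and $\mu\in\Lambda_1$, write $\lambda\sim\mu$ if $J^\pm(\lambda)$ is at finite Hausdorff distance from $J^\pm(\mu)$ for each sign. This relation is $G$-invariant. By Lemma~\ref{rigid}(1), it is an order isomorphism between a subset of $\Lambda_0$ and a subset of $\Lambda_1$.

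These subsets have countable complements. Indeed, there are countably many cuts at non-regular leaves, and each captures at most one regular leaf of $\F_0$. So by Lemma~\ref{capture}, all but countably many $\lambda\in\Lambda_0$ are regular and captured by a cut at a regular leaf $\mu\in\Lambda_1$. In turn $\mu$ is captured by a cut at some $\lambda'\in\Lambda_0$. This last cut captures both $\lambda$ and $\lambda'$, so $\lambda'=\lambda$ by Lemma~\ref{rigid}(2). Hence $\lambda\sim\mu$. The same argument applies to $\Lambda_1$.

If $\lambda\sim\mu$ and $\lambda'\sim\mu'$ with $\lambda<\lambda'$, then $\sim$ is an order isomorphism between dense subsets of $[\lambda,\lambda']$ and $[\mu,\mu']$. It extends uniquely to a homeomorphism of these intervals. The extensions are compatible with inclusions, and the interiors of such intervals form bases for the two topologies. So they define an equivariant homeomorphism $h$.

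By Proposition~\ref{coarse}, the only remaining case is that both flows are $\R$-covered. By (A3), they are then of the same type.

\medskip\noindent{\bf The flows are suspensions.} Here $G=\Z^2\rtimes\Z$. The subgroup $\Z^2$ acts on $\Lambda_i=\R$ by translations, through a nonzero homomorphism $l_i:\Z^2\to\R$. It has finite image in $H_1(M)$, so $\chi$ vanishes on it. If $l_0$ and $l_1$ were not proportional, some $g\in\Z^2$ would have $l_0(g)>0>l_1(g)$, contradicting Proposition~\ref{key}(2). So they are proportional. A fixed generator of the factor $\Z$ acts on each $\Lambda_i$ as a homothety, whose ratio is determined by its action on $\Z^2$ and by $l_i$. Placing the origins at the centers of these homotheties, we see that a linear map conjugates the two actions.

\medskip\noindent{\bf The flows are skew.} Let $\rho_i$ be the action on $\Lambda_i=\R$, with the coordinate of (A3), and choose its direction to agree with $<_i$. The translation number $\tau_i:G\to\R$ is a homogeneous quasimorphism with $|\rho_i(g)x-x-\tau_i(g)|\le1$. It is nonzero, by minimality. If $\tau_i(g)\neq0$, then $g$ moves all leaves of $\F_i$ in the corresponding direction.

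Let $E\subset\R^3$ be the span of the vectors $v(g)=(\tau_0(g),\tau_1(g),\chi(g))$. Given a basis $v(g_1),\dots,v(g_d)$ of $E$, we have $v(g_1^{n_1}\cdots g_d^{n_d})=\sum n_jv(g_j)+O(1)$. So every nonempty open cone in $E$ contains some $v(g)$.

Suppose that $\tau_0$ and $\tau_1$ are not proportional. By Proposition~\ref{key}(2), the cone $\{\tau_0>0,\ \tau_1\ne0,\ \chi>0\}$ in $E$ is empty. Taking closures, $\chi\le0$ wherever $\tau_0\ge0$, and in particular on $S$. So $\chi=0$ by Lemma~\ref{semi}(2). But the cone $\{\tau_0>0>\tau_1\}$ is nonempty, and it gives an element with $\chi(g)<0$. This contradiction shows that $\tau_1=c\tau_0$ for some $c\ne0$.

After reversing the coordinate on $\Lambda_1$ if needed, $c>0$. As in \cite{Ghys}, put
$$h(x)=\sup_{g\in G}\ \rho_1(g)^{-1}\big(c\,\rho_0(g)x\big).$$
This map is nondecreasing and equivariant, and $h(x)=cx+O(1)$. Its image is invariant, hence dense, so $h$ is continuous. The set where $h$ is locally constant is open, invariant and proper, hence empty. So $h$ is a homeomorphism.
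\end{proof}

\section{From Leaf Spaces To Orbit Equivalences}\label{orbit}

Barbot \cite{Bar95} showed that an $\R$-covered Anosov flow is determined by its weak stable foliation. We need the corresponding statement for all Anosov flows, and include a proof. The construction of the map $f$ below goes back to Haefliger \cite{Hae}.

\begin{proposition}\label{flow}
Let $X_0$ and $X_1$ be Anosov vector fields on a closed 3-manifold, with no orientability assumptions. If there is a $G$-equivariant homeomorphism $h:\Lambda_0\to\Lambda_1$, then $X_0$ and $X_1$ are isotopically equivalent.
\end{proposition}

\begin{proof}
Give the leaves of both foliations the hyperbolic metrics of (A5). We will use that a compact disk in a leaf has a foliated product neighborhood, in which distinct plaques belong to distinct leaves.

Near any point of $\Mt$ there is a continuous map into a short transversal to $\F_1$ which sends each leaf $\lambda$ into $h(\lambda)$. Extend finitely many such maps equivariantly, so that their domains cover $\Mt$. Average them with a partition of unity on $M$, using the hyperbolic center of mass in $h(\lambda)$. The product neighborhoods show that the resulting equivariant map $f:\Mt\to\Mt$ is continuous. Construct $f'$ from $h^{-1}$ in the same way.

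By compactness of $M$, the maps $f$ and $f'$ move points a bounded distance in $\Mt$, and are uniformly continuous for the leafwise metrics. The compositions $f'f$ and $ff'$ preserve each leaf and move points a bounded distance within it. So the maps $f:\lambda\to h(\lambda)$ are uniform quasi-isometries.

\begin{claim}
The map $f$ sends the forward ideal point of $\lambda$ to that of $h(\lambda)$.
\end{claim}

\begin{proof}
Suppose not, and let $\gamma_0\subset\lambda$ be an orbit. By (A5) and the Morse lemma, the forward half of $\gamma_0$ stays at bounded distance from the backward half of an orbit $\gamma_1\subset h(\lambda)$. So there are $s_n,t_n\to\infty$ and $g_n\in G$ such that $g_n\gamma_0(s_n)$ and $g_n\gamma_1(-t_n)$ converge, say to $x$ and $y$.

Let $I\subset\Lambda_1$ be the interval of leaves meeting a short strong unstable segment centered at $\gamma_1(0)$. Then $g_nI$ consists of the leaves meeting a segment through $g_n\gamma_1(-t_n)$ whose length tends to zero. On the other hand, $h^{-1}(I)$ is a neighborhood of $\lambda$. So $g_nh^{-1}(I)$ contains all the leaves meeting a long strong unstable segment centered at $g_n\gamma_0(s_n)$. For large $n$, it therefore contains a fixed interval $I'$ around the leaf through $x$. Every leaf of $h(I')$ lies in $g_nI$ for all large $n$, and so passes through $y$. This contradicts the injectivity of $h$.
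\end{proof}

By the claim and (A5), each orbit $\gamma\subset\lambda$ determines a unique orbit $H(\gamma)\subset h(\lambda)$ at finite leafwise Hausdorff distance from $f(\gamma)$. This distance is bounded by a uniform constant $R$. The map $H:\Orb_0\to\Orb_1$ is an equivariant bijection which takes stable leaves to stable leaves, and its inverse is defined in the same way by $f'$.

To see that $H$ is continuous, let $\gamma_n$ and $\gamma$ be orbits with $\gamma_n(0)\to\gamma(0)$. Choose $q_n\in H(\gamma_n)$ within leafwise distance $R$ of $f(\gamma_n(0))$. Any subsequence has a further subsequence along which $q_n$ converges, to a point $q$ in the leaf of $f(\gamma(0))$. For fixed $t$, the point $f(\gamma_n(t))$ is within leafwise distance $R$ of a point of $H(\gamma_n)$, which is reached from $q_n$ in bounded time. In the limit, $f(\gamma)$ lies in the leafwise $R$-neighborhood of the orbit of $q$. So that orbit is $H(\gamma)$, and $H(\gamma_n)\to H(\gamma)$. The same argument applies to $H^{-1}$, and (A6) completes the proof.
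\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Combine Theorem~\ref{leafthm} and Proposition~\ref{flow}.
\end{proof}

\section{Homotopies And Liouville Manifolds: Consequences And Questions}\label{cons}

\begin{proof}[Proof of Theorem~\ref{conj}]
Let $X_t$, $t\in[0,1]$, be the homotopy. The line bundles $E^s_t$ and $E^u_t$ vary continuously, so their orientation characters do not depend on $t$. Let $G'\subset G$ be the common kernel of these two characters. On the corresponding finite cover, the manifold and the flows are orientable. By Proposition~\ref{bic} and Gray's theorem, the hypotheses of Theorem~\ref{main} hold there. So Theorem~\ref{leafthm} gives a $G'$-equivariant homeomorphism $h:\Lambda_0\to\Lambda_1$. By Proposition~\ref{flow}, it is enough to make $h$ equivariant under $G$. If $G'=G$ there is nothing to do.

Suppose that the flows are not $\R$-covered. Each element of $G$ is an isometry of $\Mt$ which either preserves both orders $<_0$ and $<_1$, or reverses both. It therefore preserves the relation $\sim$ which defines $h$, and we are done.

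Suppose that they are $\R$-covered, and let $\rho_i$ be the action on $\Lambda_i$. For $g\in G$, the increasing homeomorphism $\delta(g)=h^{-1}\rho_1(g)h\,\rho_0(g)^{-1}$ commutes with $\rho_0(G')$. In the suspension case, each periodic leaf is the only fixed leaf of some element of $G'$. So $\delta(g)$ fixes a dense set and is the identity, as required.

In the skew case, every element of $G$ preserves the strip, so it preserves or reverses both leaf spaces together. Thus $M$ is orientable and $G'$ has index two. Put $\sigma(x)=x+1$. By (A2) and (A3), the attracting fixed leaves of a nontrivial element of $G'$ which fixes a leaf form a single $\sigma$-orbit. So $\delta(g)$ agrees with a power of $\sigma$ at one point, and hence everywhere, by minimality. It follows that
$$h^{-1}\rho_1(g)h=\sigma^n\rho_0(g)\qquad\text{for all }g\notin G',$$
with $n$ independent of $g$. Such an element $g$ conjugates $\sigma$ to $\sigma^{-1}$, so replacing $h$ by $h\sigma^j$ changes $n$ by $2j$. If $n$ is even, we are done.

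If $n$ is odd, we may take $n=1$. Each $g\notin G'$ exchanges the two boundary lines of the strip, so it acts on the unstable coordinate $y$ by $\sigma\rho_0(g)$. Thus $\Lambda_1$ is equivariantly homeomorphic to the unstable leaf space of $X_0$. By Proposition~\ref{flow}, $X_1$ is isotopically equivalent to $-X_0$. We exclude this with a framing invariant.

Fix a positive trivialization of $TM$. Given a projectively Anosov vector field $X$, realize $E^s$ and $E^u$ in $X^\perp$. Follow a positive frame $(X,e_s,e_u)$, with all three vectors normalized, around a loop representing $g$. Polar decomposition turns it into a path in $SO(3)$, which we lift to a path $u$ of unit quaternions, with $\mathbf i$ corresponding to the first axis. The element
$$\vartheta_X(g)=u(0)^{-1}u(1)\in\{\pm1,\pm\mathbf i\}$$
depends only on $g$ and on the projectively Anosov homotopy class of $X$. It equals $\pm\mathbf i$ when $g\notin G'$, because then $e_s$ and $e_u$ return with their signs reversed. For $-X$ the frame is $(-X,e_u,e_s)$, and this conjugates $\vartheta$ by $(\mathbf j+\mathbf k)/\sqrt2$. Hence
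$$\vartheta_{-X_0}(g)=-\vartheta_{X_0}(g)=-\vartheta_{X_1}(g)\qquad\text{for all }g\notin G'.$$
An element outside $G'$ reverses the line $\Lambda_0$, so it fixes a leaf. Therefore $-X_0$ has a closed orbit whose class $g$ is not in $G'$. On a closed orbit, $\vartheta$ is determined by the isotopy class of the oriented knot together with the band given by its local weak stable leaf. In dimension 3, topological isotopy of smooth banded knots implies smooth isotopy. So an isotopic equivalence between $-X_0$ and $X_1$ would give $\vartheta_{-X_0}(g)=\vartheta_{X_1}(g)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{class}]
Bowden--Massoni \cite{BM} show that an orbit equivalence between orientable Anosov flows is isotopic to a diffeomorphism which carries the first flow to one homotopic to the second through projectively Anosov flows. So (1) implies (2). Proposition~\ref{bic} and Gray's theorem show that (2) implies (3), and Theorem~\ref{main} shows that (3) implies (1). Clearly (4) implies (2). Finally, Gu--Shi \cite[Theorem B]{GS} show that two transitive Anosov flows related by an orbit equivalence homotopic to the identity are joined by a path of Anosov flows. So (1) implies (4) in the transitive case.
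\end{proof}

\begin{proof}[Proof of Corollary~\ref{liou}]
Outside a compact set, $\Phi$ preserves the Liouville forms, and so also the Liouville vector fields. It therefore induces coorientation-preserving contactomorphisms $f_-$ and $f_+$ from $(M_0,\xi^0_-)$ and $(M_0,\xi^0_+)$ to the two boundary components of the second Liouville domain, in one order or the other. As maps $M_0\to M_1$, both are homotopic to the composition $M_0\to V_0\to V_1\to M_1$. So they are isotopic, by (A6). Pull back the second flow and its bi-contact structure by $f_+$, exchanging the two contact structures if $f_+$ reverses orientation. The resulting supporting pair consists of $\xi^0_+$ and a contact structure isotopic to $\xi^0_-$. Theorem~\ref{main} now applies.
\end{proof}

\begin{remark}
Both contact structures are needed in Theorem~\ref{main}. As Bowden--Massoni \cite{BM} point out, some finite covers of geodesic flows studied by Barbot--Fenley \cite{BF} are inequivalent but share their negative contact structure.
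\end{remark}

We close with two problems which our results do not solve. The first is the finiteness conjecture. Bowden--Colin \cite{BC} prove it on hyperbolic manifolds, by combining their classification with the finiteness of tight contact structures \cite{CGH}. On a toroidal manifold, the latter holds only for bounded Giroux torsion and up to Dehn twists along tori, and the twists needed for $\xi_-$ and $\xi_+$ may differ. Theorem~\ref{main} reduces finiteness for orientable Anosov flows to the following question.

\begin{question}
Up to the diagonal action of the mapping class group of $M$, are there only finitely many pairs of isotopy classes $([\xi_-],[\xi_+])$ which contain a bi-contact structure supporting an Anosov flow?
\end{question}

The second concerns the transitivity assumption in part (4) of Corollary~\ref{class}, which is used only to apply \cite{GS}.

\begin{question}
Are two non-transitive Anosov flows which are homotopic through projectively Anosov flows also homotopic through Anosov flows?
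\end{question}

\end{document}
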